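\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,mathrsfs}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=magenta]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{defn*}{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{example}{Example}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bfG}{\mathbf{G}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\tM}{\widetilde{M}}
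\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ap}{\mathrm{ap}}
\newcommand{\wm}{\mathrm{wm}}
\newcommand{\Ttr}{\ensuremath{(\mathrm{T}_{\mathrm{tr}})}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title{Charfiniteness of higher rank arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every irreducible lattice in a higher rank semisimple group over local fields is charfinite, with no assumption on property (T), cocompactness or the characteristic. This establishes Connes' character rigidity conjecture for these lattices. More generally, a higher rank arithmetic group is charfinite if and only if its abelianization is finite. In characteristic zero, the key step is a uniform spectral gap for all unitary representations that generate a finite von Neumann algebra. It yields property $(\tau)$ without the congruence subgroup property. In positive characteristic we use a different argument, based on central sequences, which also shows that the simple groups of Burger and Mozes have exactly two extremal characters.
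\end{abstract}

\maketitle

\section{Introduction and statements of the main results}

Let $\Gamma$ be a countable group. It acts by conjugation on the compact convex set $\cP(\Gamma)$ of positive definite functions with value $1$ at the identity. The fixed points of this action are the \emph{characters} of $\Gamma$. The GNS representation $\pi_\varphi$ of a character $\varphi$ generates a finite von Neumann algebra $M_\varphi$, which is a factor exactly when $\varphi$ is extremal. We write $\Rad(\Gamma)$ for the amenable radical of $\Gamma$. The following terminology is due to Bader, Boutonnet, Houdayer and Peterson.

\begin{defn*}[\cite{BBHP}]
Consider the following conditions on $\Gamma$.
\begin{itemize}
\item[(P1)] There is a character in each nonempty invariant compact convex subset of $\cP(\Gamma)$.
\item[(P2)] If an extremal character $\varphi$ is not supported on $\Rad(\Gamma)$, then $M_\varphi$ is amenable.
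\item[(P3)] The group $\Rad(\Gamma)$ is finite.
\item[(P4)] For each $d\geq 1$, there are finitely many classes of $d$-dimensional unitary representations of $\Gamma$.
\item[(P5)] If an extremal character $\varphi$ is not supported on $\Rad(\Gamma)$, then $\dim M_\varphi<\infty$.
\end{itemize}
The group $\Gamma$ is \emph{charmenable} if (P1) and (P2) hold, and \emph{charfinite} if all five conditions hold.
\end{defn*}

For a higher rank lattice, (P5) is known as \emph{character rigidity}. When the center is trivial, it says that $L(\Gamma)$ is the only $\mathrm{II}_1$ factor generated by a representation of $\Gamma$. Connes conjectured that it holds for all irreducible higher rank lattices (see \cite{Jo00} and \cite[Problem 4.2]{Ho21}).

Let us review what is known. Bekka \cite{Be07} treated $\SL_n(\Z)$ for $n\geq3$, and Peterson \cite{Pe14} treated higher rank lattices with property (T); see also \cite{CP13}. Following \cite{BH21,BBHP}, Bader, Boutonnet and Houdayer \cite{BBH} proved that all higher rank arithmetic groups are charmenable. They obtained charfiniteness when one of the noncompact local factors has property (T). Without such a factor, Peterson and Thom \cite{PT16} handled $\SL_2$ over rings of $S$-integers. Dogon, Glasner, Gorfine, Hanany and Levit \cite{DGGHL} then handled all non-uniform lattices in characteristic different from $2$. Both of these works use unipotent elements of the lattice. Recently, Machado and Yifrach \cite{MY26} proved the Stuck--Zimmer conjecture for all irreducible lattices in higher rank semisimple real Lie groups with finite center. This accounts for the characters that come from measure preserving actions. Character rigidity remained open for uniform lattices in products of rank one groups, for instance in $\SL_2(\R)\times\SL_2(\R)$.

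Our first result settles all cases.

\begin{letterthm}\label{thm:lattices}
For $1\leq i\leq r$, let $k_i$ be a local field and $\bfG_i$ a connected, $k_i$-isotropic, almost $k_i$-simple algebraic $k_i$-group. Assume that $\sum_i\rk_{k_i}(\bfG_i)\geq2$. Then every irreducible lattice in $\prod_i\bfG_i(k_i)$ is charfinite.
\end{letterthm}

The case $r=1$ is \cite[Theorem A]{BBH}. By \cite[Section 3]{BBHP}, the ergodic invariant random subgroups and the uniformly recurrent subgroups of a charfinite group are finite. So the Stuck--Zimmer theorem holds for all the lattices in Theorem \ref{thm:lattices}. Character rigidity for Lie groups with arbitrary center is deduced in Remark \ref{rem:center}.

\begin{example}
The norm one group of an order in a quaternion division algebra over $\Q(\sqrt2)$ that splits at both real places is a uniform lattice in $\SL_2(\R)\times\SL_2(\R)$. For distinct odd primes $p$ and $q$, the norm one group of the Hamilton quaternions over $\Z[1/pq]$ is a uniform lattice in $\SL_2(\Q_p)\times\SL_2(\Q_q)$. These groups are charfinite.
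\end{example}

Now let $K$ be a global field, $\bfG$ a connected almost $K$-simple algebraic $K$-group, and $S$ a possibly infinite set of places of $K$ that contains the Archimedean ones. Let $\mathscr O_S\subset K$ be the ring of elements that are integral outside $S$. A subgroup of $\bfG(K)$ is \emph{$S$-arithmetic} if it is commensurable with $\bfG(\mathscr O_S)$. It has \emph{higher rank} if $\sum_{v\in S}\rk_{K_v}(\bfG)\geq2$. We remove the property (T) hypothesis from \cite[Theorem B]{BBH}, and we replace its other hypothesis by a necessary and sufficient condition.

\begin{letterthm}\label{thm:arithmetic}
A higher rank $S$-arithmetic group $\Gamma\leq\bfG(K)$ is charfinite if and only if its abelianization is finite. In particular, $\Gamma$ is charfinite whenever $S$ is finite or $\bfG$ is simply connected.
\end{letterthm}

The group $\PGL_2(\Q)$ shows that the abelianization can be infinite.

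In characteristic zero, both theorems come from a spectral gap result. Call a unitary representation on a separable Hilbert space \emph{tracial} if it generates a finite von Neumann algebra.

\begin{letterthm}\label{thm:gap}
Let $\Gamma$ be a lattice as in Theorem \ref{thm:lattices}, with all $k_i$ of characteristic zero, or a higher rank $S$-arithmetic group over a number field with finite abelianization. There are a finite set $F\subset\Gamma$ and $\eps>0$ such that every tracial representation of $\Gamma$ with an $(F,\eps)$-invariant unit vector has a nonzero invariant vector.
\end{letterthm}

Finite dimensional representations are tracial. So these groups have property (T;FD) of Lubotzky and Zimmer \cite{LZ89}, and property $(\tau)$ with respect to \emph{all} their finite index subgroups. To our knowledge, these properties were previously obtained either from a factor with property (T) or from the congruence subgroup property. Dogon and Vigdorovich \cite{DV25} proved that, for higher rank irreducible lattices with (T;FD) in center-free semisimple Lie groups, character rigidity is equivalent to hyperfinite Hilbert--Schmidt stability. By Theorems \ref{thm:lattices} and \ref{thm:gap}, all higher rank irreducible lattices in these Lie groups are stable in that sense.

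Our argument in positive characteristic is geometric, and it applies to nonlinear lattices as well. We write $\Aut^+(T)$ for the group of automorphisms of a tree $T$ that preserve its bipartition.

\begin{letterthm}\label{thm:trees}
Let $r\geq2$. For $1\leq i\leq r$, let $T_i$ be a locally finite biregular tree with degrees at least $3$, and let $G_i<\Aut^+(T_i)$ be a closed subgroup that is $2$-transitive on $\partial T_i$. Let $\Gamma<\prod_iG_i$ be a cocompact lattice whose image in $\prod_{j\neq i}G_j$ is dense for every $i$. Then $\Gamma$ is charfinite.

In particular, the only extremal characters of the finitely presented simple groups of Burger and Mozes \cite{BM00b} are $1$ and $\delta_e$.
\end{letterthm}

These lattices were shown to be charmenable in \cite[Theorem D]{BBHP}, where their charfiniteness is stated as an open problem. That paper also asks for an infinite, finitely generated, simple, charfinite group.

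We rely on charmenability throughout. What has to be proved is that these groups cannot generate the hyperfinite $\mathrm{II}_1$ factor. We give two independent arguments.

The proof of Theorem \ref{thm:gap} plays a lower bound on multiplicities against an upper bound on traces. This is the method of Sarnak and Xue \cite{SX91}, which Kelmer and Sarnak \cite{KS09} applied to irreducible lattices in products. We induce a tracial representation of $\Gamma$ to $G=\prod_iG_i$. The part of the induced representation on which one factor $G_j$ acts almost trivially is a representation of another factor $G_i$. Unless $G_i$ acts trivially on it, its von Neumann dimension at scale $\delta$ grows at least like a fixed power of $1/\delta$. On the other hand, the random walk twisted by the representation is dominated by the untwisted walk on $G/\Gamma$. This bounds the same dimension by a very small power of $1/\delta$. Thus a spectral gap on the single space $G/\Gamma$ gives a uniform gap for all tracial representations. The initial gap comes from Clozel's theorem \cite{Cl03}.

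For products of trees we use no initial gap. We show instead that a character which does not vanish off the center generates a factor without nontrivial central sequences. The idea of transferring almost invariance from one factor to another goes back to Margulis' normal subgroup theorem. It is also central to \cite{Sh00,BGL24,MY26}. In our situation, a variant of an argument of Creutz and Peterson \cite{CP13} gives such a transfer, but only for uniformly bounded sequences. To exploit it, we write a central sequence as a Laplacian and truncate the gradient of the potential. The gradient turns out to tend to zero in measure, and then so does the central sequence.

We do not prove Theorem \ref{thm:gap} in positive characteristic. We also do not address the Stuck--Zimmer conjecture for actions of the ambient semisimple group.

Section \ref{sec:prelim} collects the results we quote and some permanence properties. Sections \ref{sec:gap} and \ref{sec:central} contain the two arguments just described. The four theorems are deduced in Section \ref{sec:proofs}.

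{\hypersetup{linkcolor=black}\tableofcontents}

\section{Preliminaries}\label{sec:prelim}

\subsection{Algebraic and arithmetic groups}\label{ss:alg}

Let $k$ be a local field and let $L$ be the group of $k$-points of a simply connected, $k$-isotropic, almost $k$-simple group. We use three standard facts.
\begin{itemize}
\item Every proper normal subgroup of $L$ is finite and central \cite[I.1.5.6 and I.2.3.1]{Ma91}.
\item $L$ has the \emph{Howe--Moore property}: the coefficients of a unitary representation without nonzero invariant vectors vanish at infinity \cite[Theorem 5.1]{HM79}.
\item The only continuous character of $L$ is $1$ \cite[Proposition 2.2]{BBHP}. Hence every continuous homomorphism from $L$ to the unitary group of a finite von Neumann algebra is trivial.
\end{itemize}

Let $K$, $\bfG$ and $S$ be as in the introduction. Denote by $\A$ the adeles of $K$ and by $\A^S$ the adeles away from $S$. The $S$-arithmetic groups are the subgroups of $\bfG(K)$ commensurable with $\bfG(K)\cap U$, where $U<\bfG(\A^S)$ is any compact open subgroup. If $S$ is finite, they are lattices in the product of the noncompact groups $\bfG(K_v)$, $v\in S$.

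Suppose that $\bfG$ is simply connected and absolutely almost simple. Let $\Gamma$ be $S$-arithmetic, and let $S'\subset S$ be a set of isotropic places that omits at least one isotropic place of $S$. Then $\Gamma$ is dense in the restricted product $\prod'_{v\in S'}\bfG(K_v)$. Indeed, its closure has finite index by strong approximation \cite[Theorem II.6.8]{Ma91}, and the factors have no proper subgroup of finite index.

\begin{thm}[{\cite[Theorem B]{BBH}, \cite[Section 7]{BBHP}}]\label{thm:known}
Let $\Gamma\leq\bfG(K)$ be a higher rank $S$-arithmetic group.
\begin{enumerate}[\rm(1)]
\item $\Gamma$ is charmenable, and $\Rad(\Gamma)$ is the intersection of $\Gamma$ with the finite center of $\bfG$.
\item If $S$ is finite or $\bfG$ is simply connected, then $\Gamma$ satisfies {\rm(P4)}.
\item If $\bfG$ is simply connected and absolutely almost simple, and $\rk_{K_v}(\bfG)\geq2$ for some $v\in S$, then $\Gamma$ is charfinite.
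\end{enumerate}
\end{thm}

Note that (P4) forces the abelianization to be finite, since an infinite abelian group has infinitely many one-dimensional representations.

\begin{thm}[{Clozel \cite[Th\'eor\`eme 3.1]{Cl03}}]\label{thm:clozel}
Let $K$ be a number field, $\bfG$ a simply connected absolutely almost simple $K$-group, and $v$ a place at which $\bfG$ is isotropic. Then $\bfG(K_v)$ has no almost invariant vectors in the space $L^2_0(\bfG(\A)/\bfG(K))$ of functions of mean zero.
\end{thm}

The next lemma reduces everything to simply connected arithmetic groups.

\begin{lem}\label{lem:reduction}
Let $\Gamma$ be a lattice as in Theorem \ref{thm:lattices}, or a higher rank $S$-arithmetic group with finite abelianization. Then $\Gamma$ has a finite index subgroup isomorphic to $\Lambda/F$, where $F\lhd\Lambda$ is finite and $\Lambda$ is a higher rank arithmetic subgroup of a simply connected absolutely almost simple group over a global field of the same characteristic.
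\end{lem}

\begin{proof}
A lattice as in Theorem \ref{thm:lattices} is finitely generated (\cite[Section IX.3]{Ma91}, \cite{Ra89}), and so is residually finite by Malcev's theorem. A finite index subgroup thus embeds as an irreducible lattice in the product of the adjoint groups. By the arithmeticity theorem (\cite[Theorem IX.1.11]{Ma91}, \cite{Ve88}), a further finite index subgroup is isomorphic to a higher rank $S$-arithmetic group with $S$ finite. The latter has finite abelianization by Theorem \ref{thm:known}(2). So it suffices to treat the second case.

Let $p:\widetilde\bfG\to\bfG$ be the simply connected cover and put $\Lambda=\widetilde\bfG(K)\cap p^{-1}(\Gamma)$. Since $p$ is a finite morphism, the map $\widetilde\bfG(\A^S)\to\bfG(\A^S)$ is proper. Hence $\Lambda$ is $S$-arithmetic. Since $p$ is a central isogeny, $p(\widetilde\bfG(K))$ contains the commutator subgroup of $\bfG(K)$. So $p(\Lambda)$ contains $[\Gamma,\Gamma]$ and has finite index in $\Gamma$. Finally, $\widetilde\bfG$ is the restriction of scalars of a simply connected absolutely almost simple group over a finite separable extension of $K$. This identifies $\Lambda$ with a higher rank arithmetic subgroup of that group.
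\end{proof}

\subsection{Tracial representations}\label{ss:tracial}

The class of tracial representations is closed under subrepresentations, countable direct sums, restriction to subgroups and induction from finite index subgroups. If $\pi$ is tracial, then $M=\pi(\Gamma)''$ carries a faithful normal tracial state $\tau$, and $\pi$ is quasi-equivalent to the representation of $\Gamma$ on $L^2(M,\tau)$ by left multiplication. The existence of invariant vectors, or of almost invariant vectors, depends only on the quasi-equivalence class.

If $\varphi$ is a character, then $\pi_\varphi\otimes\overline{\pi_\varphi}$ is tracial. It has almost invariant vectors when $M_\varphi$ is amenable \cite[Theorem 5.1]{Be90}. It has a nonzero invariant vector if and only if $\pi_\varphi$ has a nonzero finite dimensional subrepresentation. For extremal $\varphi$, this means that $\dim M_\varphi<\infty$.

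\begin{defn}
A countable group has \emph{property} \Ttr{} if each of its tracial representations with almost invariant vectors has a nonzero invariant vector.
\end{defn}

Taking direct sums shows that \Ttr{} is equivalent to the conclusion of Theorem \ref{thm:gap}. By the preceding paragraph,
\begin{equation}\label{eq:P5}
\text{(P2) and \Ttr{} together imply (P5).}
\end{equation}

\begin{lem}\label{lem:Ttr}
Property \Ttr{} passes to quotients, to finite index subgroups and to finite index overgroups.
\end{lem}

\begin{proof}
This is clear for quotients, and it follows by induction of representations for finite index subgroups. For overgroups, we may therefore assume that $\Lambda\lhd\Gamma$ is a normal subgroup of finite index with \Ttr{}. Let $(\pi,\cH)$ be a tracial representation of $\Gamma$ without nonzero invariant vectors. There are no almost invariant vectors in $\cH^\Lambda$, because $\Gamma/\Lambda$ is finite. There are none in $\cH\ominus\cH^\Lambda$, because $\Lambda$ has \Ttr{}.
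\end{proof}

We will twice use the following construction. Let $\Gamma\to L$ be a homomorphism with dense image into a totally disconnected locally compact group. For a compact open subgroup $U<L$, let $\Gamma_U$ be its preimage in $\Gamma$. In a unitary representation $\rho$ of $\Gamma$, call a vector \emph{$L$-smooth} if it is fixed by some $\Gamma_U$. The $L$-smooth vectors form an invariant subspace, and on its closure $\rho$ extends to a continuous representation of $L$. Explicitly, if $\xi$ is fixed by $\Gamma_U$, then $g\in L$ sends $\xi$ to $\rho(\gamma)\xi$, where $\gamma\in\Gamma$ is any element with image in $gU$.

\begin{lem}\label{lem:infiniteS}
Let $\bfG$ be simply connected and absolutely almost simple, and let $\Gamma\leq\bfG(K)$ be a higher rank $S$-arithmetic group. There are a finite set $S_0\subset S$ and a higher rank $S_0$-arithmetic subgroup $\Gamma_0\leq\Gamma$ such that, in every tracial representation of $\Gamma$, the $\Gamma_0$-invariant vectors are $\Gamma$-invariant.
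\end{lem}

\begin{proof}
There are only finitely many anisotropic places. Choose a finite set $S_0\subset S$ that contains the Archimedean places and the anisotropic places of $S$, with $\sum_{v\in S_0}\rk_{K_v}(\bfG)\geq2$. Then $\Gamma$ has dense image in $L=\prod'_{v\in S\setminus S_0}\bfG(K_v)$. Fix a compact open subgroup $U<L$ and put $\Gamma_0=\Gamma_U$. This group is $S_0$-arithmetic.

Let $\pi$ be a tracial representation of $\Gamma$. The representation of $L$ on the closure of the $L$-smooth vectors generates the same von Neumann algebra as $\Gamma$ does on that subspace, and this algebra is finite. So each $\bfG(K_v)$ with $v\in S\setminus S_0$ acts trivially. These groups generate a dense subgroup of $L$. Hence every $L$-smooth vector is $\Gamma$-invariant.
\end{proof}

\subsection{Permanence of charfiniteness}

A unitary representation splits into an almost periodic part, spanned by its finite dimensional subrepresentations, and a weakly mixing part. The splitting does not change on restriction to a finite index subgroup. Accordingly, each $\varphi\in\cP(\Gamma)$ is uniquely a sum $\varphi_\ap+\varphi_\wm$ of positive definite functions whose GNS representations are almost periodic and weakly mixing. If $\varphi$ is conjugation invariant, so are both summands.

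\begin{lem}\label{lem:decomposition}
Let $\varphi$ be a character of an infinite charfinite group $\Lambda$. Then $\varphi_\wm$ is supported on $\Rad(\Lambda)$. If $M_\varphi$ is amenable, then $\varphi_\ap\neq0$.
\end{lem}

\begin{proof}
Write $\varphi$ as an integral of extremal characters. By (P4) and (P5), countably many of them are finite dimensional, and the others are supported on the finite group $\Rad(\Lambda)$. The GNS representation of a finitely supported positive definite function is contained in the regular representation, which is weakly mixing. This proves the first assertion.

If $\varphi_\ap=0$, then $\pi_\varphi\otimes\overline{\pi_\varphi}$ is contained in a multiple of the regular representation. The group $\Lambda$ is not amenable, by (P3). So this representation has no almost invariant vectors, and $M_\varphi$ is not amenable.
\end{proof}

For character rigidity, statements close to the next lemma are proved in \cite[Section 4]{DGGHL}.

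\begin{lem}\label{lem:overgroup}
\begin{enumerate}[\rm(1)]
\item The quotient of a charfinite group by a finite normal subgroup is charfinite.
\item If $\Gamma$ has an infinite charfinite normal subgroup $\Lambda$ of finite index, then $\Gamma$ is charfinite.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $F\lhd\Gamma$ is finite, then $\cP(\Gamma/F)$ is a closed invariant face of $\cP(\Gamma)$, and $\Rad(\Gamma/F)=\Rad(\Gamma)/F$. The five conditions follow.

(2) The group $R=\Rad(\Gamma)$ meets $\Lambda$ in $\Rad(\Lambda)$, so it is finite. Condition (P4) follows from Frobenius reciprocity. The elements with finite conjugacy class form an amenable normal subgroup, so they lie in $R$.

Let $\varphi\in\cP(\Gamma)$ restrict to a character of $\Lambda$. We claim that $\varphi_\wm\in\ell^2(\Gamma)$. Write $\varphi_\wm(\gamma)=\langle\rho(\gamma)\xi,\xi\rangle$. By Lemma \ref{lem:decomposition}, $\varphi_\wm$ vanishes on $\Lambda\setminus R$. So $\rho(\gamma)\xi\perp\rho(\gamma')\xi$ whenever $\gamma\Lambda=\gamma'\Lambda$ and $\gamma R\neq\gamma'R$. Bessel's inequality gives $\sum_\gamma|\varphi_\wm(\gamma)|^2\leq[\Gamma:\Lambda]\,|R|$, as claimed.

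Suppose that $\varphi$ is an extremal character of $\Gamma$ with $\dim M_\varphi=\infty$. Then $\varphi=\varphi_\wm$ is a square summable class function, so it is supported on $R$. This proves (P5), and hence (P2).

Finally, let $\mathscr C\subset\cP(\Gamma)$ be nonempty, invariant, compact and convex. Applying (P1) for $\Lambda$ to the set of restrictions, we find $\varphi\in\mathscr C$ that restricts to a character of $\Lambda$. The conjugation orbit of $\varphi_\ap$ is relatively norm compact in $\ell^\infty(\Gamma)$. The orbit of $\varphi_\wm$ is bounded in $\ell^2(\Gamma)$, and so is relatively weakly compact in $\ell^\infty(\Gamma)$. Thus the norm closed convex hull of the orbit of $\varphi$ is a weakly compact subset of $\mathscr C$. It contains a fixed point by the Ryll-Nardzewski theorem.
\end{proof}

\section{Spectral gap for tracial representations}\label{sec:gap}

In this section $G=G_1\times\dots\times G_r$ with $r\geq2$. Each $G_i$ is the group of $k_i$-points of a simply connected, $k_i$-isotropic, almost $k_i$-simple group, where $k_i$ is a local field of characteristic zero. We fix a lattice $\Gamma<G$ and normalize the Haar measure $m$ so that $G/\Gamma$ has measure one. We write $\lambda$ for the representation of $G$ on $L^2(G/\Gamma)$, and $\lambda_0$ for its restriction to $L^2_0(G/\Gamma)$.

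\begin{thm}\label{thm:transfer}
Assume that no factor $G_j$ has almost invariant vectors in $L^2_0(G/\Gamma)$. Then $\Gamma$ has property \Ttr{}.
\end{thm}

We first construct many orthogonal translates in an arbitrary representation of a factor $L=G_i$. Let $k$ be the closure of $\Q$ in $k_i$, so that $k=\R$ or $k=\Q_p$, and view $L$ as a Lie group over $k$. By the Jacobson--Morozov theorem, there is an algebraic homomorphism $\SL_2(k)\to L$ with finite kernel. Let $u_t\in L$ be the image of $\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$. Put $J=\Z$ if $k=\R$, and let $J$ be a set of representatives for $\Q_p/\Z_p$ if $k=\Q_p$. In both cases, there are infinitely many positive integers $n$ such that
\begin{equation}\label{eq:count}
\#\{t\in J:|t|\leq n\}\geq n.
\end{equation}

\begin{lem}\label{lem:wandering}
Let $(\sigma,\cK)$ be a nonzero separable unitary representation of $L$ without nonzero invariant vectors. There is a nonzero projection $e\in\sigma(L)''$ such that the projections $\sigma(u_t)e\sigma(u_t)^*$, $t\in J$, are pairwise orthogonal.
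\end{lem}

\begin{proof}
By the Howe--Moore property, no nonzero vector is fixed by all the $u_t$. Identify $k$ with its dual by means of an additive character $\chi$ with kernel $\Z$ or $\Z_p$. The diagonal subgroup of $\SL_2(k)$ acts on $k\setminus\{0\}$ with stabilizer $\{\pm1\}$. Its orbits are the cosets of the group of squares, which are open and finite in number.

By Mackey's theory of semidirect products \cite[Chapter 6]{Fo95}, the restriction of $\sigma$ to the upper triangular group is a direct sum of irreducible representations. Each of them is realized on $L^2(O,\mathrm d\xi)$ for some orbit $O$, where $\mathrm d\xi$ is additive Haar measure and $u_t$ acts as multiplication by $\chi(t\xi)$. Let $L^2(O)\otimes\mathscr W$ be a nonzero isotypic component. Then $\mathrm B(L^2(O))\otimes1$, extended by zero, is contained in $\sigma(L)''$.

The set $O$ is open and stable under multiplication by squares. So it contains a set $X$ which is an interval of length one if $k=\R$, and a coset of $\Z_p$ if $k=\Q_p$. The functions $\xi\mapsto\chi(t\xi)1_X(\xi)$, $t\in J$, are pairwise orthogonal. We take for $e$ the projection onto $1_X\otimes\mathscr W$.
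\end{proof}

Now let $(M,\tau)$ be a separable tracial von Neumann algebra and $\pi:\Gamma\to\cU(M)$ a homomorphism. Let $\cH$ be the Hilbert space of measurable maps $F:G\to L^2(M)$ such that
\[
F(g\gamma)=\pi(\gamma)^{-1}F(g)\quad(\gamma\in\Gamma),\qquad\|F\|^2=\int_{G/\Gamma}\|F(g)\|_2^2\dd m<\infty.
\]
The induced representation is given by $(\sigma(h)F)(g)=F(h^{-1}g)$. It commutes with the right action of $M$ defined by $(Fx)(g)=F(g)x$. For $F,W\in\cH$, put
\[
\langle F,W\rangle_M=\int_{G/\Gamma}F(g)^*W(g)\dd m\in L^1(M).
\]

\begin{prop}\label{prop:transfer}
There is a constant $D\geq1$, depending only on $L=G_i$, with the following property. Let $j\neq i$, let $\mu$ be a symmetric probability measure on $G_j$, and suppose that $\|\lambda_0(\mu)\|\leq\theta$ for some $0<\theta<1$. Then, for every $(M,\tau,\pi)$ as above,
\[
\big\|\sigma(\mu)|_{\cH\ominus\cH^L}\big\|\leq\theta^{1/D}.
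\]
\end{prop}

\begin{proof}
Fix a norm on the $k$-vector space $\operatorname{Lie}(L)$, and let $\mathfrak b_\delta$ be the closed ball of radius $\delta$. Since $\Ad(u_t)$ is polynomial in $t$, there are $C,d\geq1$ such that $\|\Ad(u_t)^{-1}\|\leq Cn^d$ whenever $n\geq1$ and $|t|\leq n$. Put $D=d\dim_kL$.

The operator $P=\sigma(\mu)$ is self-adjoint, and it commutes with $\sigma(L)$ and with the right action of $M$. Let $\kappa>0$ and $s=\theta^\kappa$. Let $E$ be the spectral projection of $P$ associated with $\{x\in\R:|x|\geq s\}$. Assume that $\cK=E(\cH\ominus\cH^L)$ is nonzero. It suffices to show that $\kappa\geq1/D$.

\smallskip
\noindent\textbf{Step 1: a Bessel inequality.}
The subspace $\cK$ is invariant under $L$ and $M$. Let $e$ be the projection on $\cK$ given by Lemma \ref{lem:wandering}. It commutes with the right action of $M$. Take a nonzero $F\in e\cK$. After multiplying $F$ on the right by a spectral projection of $\langle F,F\rangle_M$ and rescaling, we may assume that $F\neq0$ and $\langle F,F\rangle_M\leq1$.

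Put $F_t=\sigma(u_t)F$ for $t\in J$. The maps $x\mapsto F_tx$ extend to contractions $V_t:L^2(M)\to\cH$. Their ranges are pairwise orthogonal and are contained in $E\cH$. Moreover $V_t^*W=\langle F_t,W\rangle_M$. Therefore
\begin{equation}\label{eq:bessel}
\sum_{t\in J}\|\langle F_t,W\rangle_M\|_2^2\leq\|EW\|^2\qquad(W\in\cH).
\end{equation}

\smallskip
\noindent\textbf{Step 2: the upper bound.}
Let $B\subset G$ be a compact identity neighborhood with $m(B)<1$. Let $g\in G$ satisfy $B^{-1}B\cap g\Gamma g^{-1}=\{e\}$. Define $W\in\cH$ by
\[
W(bg\gamma)=m(B)^{-1}\pi(\gamma)^{-1}\qquad(b\in B,\ \gamma\in\Gamma),
\]
and $W=0$ outside $Bg\Gamma$. The scalar function $w=\|W(\cdot)\|_2$ on $G/\Gamma$ has integral $1$ and $L^2$-norm $m(B)^{-1/2}$. By the triangle inequality, $\|(P^\ell W)(\cdot)\|_2\leq\lambda(\mu)^\ell w$ almost everywhere, for every $\ell\geq1$. Hence
\[
\|EW\|\leq s^{-\ell}\|P^\ell W\|\leq s^{-\ell}\big(1+\theta^\ell m(B)^{-1/2}\big).
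\]
Choose the least $\ell$ with $\theta^\ell\leq m(B)^{1/2}$. Then $s^{-\ell}\leq s^{-1}m(B)^{-\kappa/2}$, and so
\[
\|EW\|^2\leq4s^{-2}m(B)^{-\kappa}.
\]

Let $R_B$ be the averaging operator on $\cH$ defined by $(R_BF')(g)=m(B)^{-1}\int_BF'(bg)\dd m(b)$. Then $\langle F_t,W\rangle_M=(R_BF_t)(g)^*$. Because $\tau$ is a trace, this element has the same $2$-norm as $(R_BF_t)(g)$. So \eqref{eq:bessel} gives
\begin{equation}\label{eq:upper}
\sum_{t\in J}\|(R_BF_t)(g)\|_2^2\leq4s^{-2}m(B)^{-\kappa}.
\end{equation}

\smallskip
\noindent\textbf{Step 3: the lower bound.}
By absolute continuity of the integral, there is a compact set $\Omega\subset G/\Gamma$ such that $\|1_YF\|\leq\|F\|/4$ for every measurable $Y\subset G/\Gamma$ whose measure is at most that of the complement of $\Omega$. Since the measure is invariant,
\[
\|1_\Omega F_t\|\geq\tfrac34\|F\|\qquad(t\in J).
\]
Choose a compact identity neighborhood $B'$ in the product of the factors other than $L$, and $\delta>0$, so small that $B_0=B'\times\exp(\mathfrak b_\delta)$ has the following properties:
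\begin{itemize}
\item $m(B_0)<1$, and $B_0^{-1}B_0\cap g\Gamma g^{-1}=\{e\}$ whenever $g\Gamma\in\Omega$;
\item $\|\sigma(b)F-F\|\leq\|F\|/4$ for all $b\in B_0$.
\end{itemize}
For $n\geq1$, put $B_n=B'\times\exp(\mathfrak b_{\delta/(Cn^d)})\subset B_0$. There is $c>0$ such that $m(B_n)\geq cn^{-D}$ for all $n$.

If $|t|\leq n$, then $u_t^{-1}B_nu_t\subset B_0$. It follows that $\|R_{B_n}F_t-F_t\|\leq\|F\|/4$, and hence that $\|1_\Omega R_{B_n}F_t\|\geq\|F\|/2$. Integrate \eqref{eq:upper} over $\Omega$, with $B=B_n$. For every $n$ that satisfies \eqref{eq:count}, we obtain
\[
\frac n4\|F\|^2\leq\sum_{t\in J}\|1_\Omega R_{B_n}F_t\|^2\leq4s^{-2}c^{-\kappa}n^{D\kappa}.
\]
Letting $n\to\infty$ gives $D\kappa\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
By \cite[Proposition G.4.2]{BHV08}, each $G_j$ carries a symmetric probability measure $\mu_j$ with $\|\lambda_0(\mu_j)\|<1$. Let $\pi$ be a tracial representation of $\Gamma$ without nonzero invariant vectors. We may assume that it acts on $L^2(M)$, where $M=\pi(\Gamma)''$. The induced representation $(\sigma,\cH)$ has no nonzero $G$-invariant vector. Hence
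\[
\cH=\bigoplus_{i=1}^r\cH_i,\qquad\cH_i=\cH^{G_1\cdots G_{i-1}}\ominus\cH^{G_1\cdots G_i}.
\]
Each $\cH_i$ is $G$-invariant and orthogonal to $\cH^{G_i}$. By Proposition \ref{prop:transfer}, $\|\sigma(\mu_j)|_{\cH_i}\|<1$ for any $j\neq i$. So $\sigma$ has no almost invariant vectors. Almost invariant vectors of $\pi$ would induce almost invariant vectors of $\sigma$ (see the proof of \cite[Theorem 1.7.1]{BHV08}). Thus $\pi$ has none.
\end{proof}

\section{Central sequences}\label{sec:central}

Let $T$ be a locally finite tree with all degrees at least $3$. Let $H$ be a totally disconnected, locally compact, second countable group that acts continuously and properly on $T$ and preserves the bipartition. We say that the action satisfies $(*)$ if $H$ has a closed normal subgroup $H^+$ such that
\begin{itemize}
\item the stabilizer in $H^+$ of each vertex is transitive on each sphere around that vertex;
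\item $H^+$ has the Howe--Moore property.
\end{itemize}
In that case $H^+$ is transitive on edges, on vertices of a given type, and on ordered pairs of vertices of a given type at distance $2$. In particular, $H^+$ is cocompact in $H$.

We need two families of examples. The first is the group of points of a simply connected, absolutely almost simple group of rank one over a non-Archimedean local field, acting on its Bruhat--Tits tree \cite{Ti79}. Here $H^+=H$, and the kernel of the action is the center. The second is a closed subgroup $H<\Aut^+(T)$ that is $2$-transitive on $\partial T$. Here $H^+$ is the intersection of the open subgroups of finite index, and $(*)$ holds by \cite[Lemma 3.1.1 and Proposition 3.1.2]{BM00a} and \cite[Proposition 4.2]{BM00b}.

\begin{thm}\label{thm:full}
Let $r\geq2$, and for $1\leq i\leq r$ let $G_i\curvearrowright T_i$ satisfy $(*)$. Let $\Gamma<G=\prod_iG_i$ be a lattice with dense image in each $G_i$. Let $\varphi$ be an extremal character of $\Gamma$. Assume that, for each $i$, there is $\gamma\in\Gamma$ that acts nontrivially on $T_i$ and satisfies $\varphi(\gamma)\neq0$. Write $\pi=\pi_\varphi$ and $(M,\tau)$ for the factor $M_\varphi$ with its trace.

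If $(x_n)$ is a bounded sequence in $M$ such that $\|[x_n,\pi(\gamma)]\|_2\to0$ for all $\gamma\in\Gamma$, then $\|x_n-\tau(x_n)1\|_2\to0$. In particular, if $M$ is amenable, then it is finite dimensional.
\end{thm}

The last assertion follows from the first. Indeed, an amenable separable $\mathrm{II}_1$ factor is hyperfinite \cite{Co76}, and so it has nontrivial central sequences.

We keep the notation and the assumptions of Theorem \ref{thm:full} for the rest of this section. The component of $g\in G$ in $G_i$ is denoted by $g_i$. The first lemma uses Bekka's orthogonality trick \cite{Be07}.

\begin{lem}\label{lem:hyperbolic}
For each $i$, there is $\gamma\in\Gamma$ that acts hyperbolically on $T_i$ and satisfies $\varphi(\gamma)\neq0$.
\end{lem}

\begin{proof}
Suppose not. By assumption, there is then $\gamma$ with $\varphi(\gamma)\neq0$ whose fixed set in $T_i$ is a nonempty proper subtree. This subtree lies in a half-tree $A$. The group $G_i$ is transitive on edges, edge stabilizers are open, and $\Gamma$ has dense image in $G_i$. So for every $n$ there are $\delta_1,\dots,\delta_n\in\Gamma$ such that the half-trees $\delta_lA$ are pairwise disjoint.

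The conjugates $\gamma^{(l)}=\delta_l\gamma\delta_l^{-1}$ are elliptic, with pairwise disjoint fixed sets. Hence $(\gamma^{(l)})^{-1}\gamma^{(l')}$ is hyperbolic for $l\neq l'$ \cite[I.6.5]{Se80}. The unitaries $\pi(\gamma^{(l)})$ are therefore orthonormal in $L^2(M)$, and each has trace $\varphi(\gamma)$. Bessel's inequality gives $n|\varphi(\gamma)|^2\leq1$ for all $n$, a contradiction.
\end{proof}

Fix $i$, and let $(\tM,\tau)$ be a tracial von Neumann algebra that contains $(M,\tau)$. The group $\Gamma$ acts on $\tM$ by $\Ad\pi$. In the notation of Subsection \ref{ss:tracial}, the $G_i$-smooth elements form the $*$-algebra
\[
Q_0=\bigcup_U\big(\pi(\Gamma_U)'\cap\tM\big),
\]
where $U$ ranges over the compact open subgroups of $G_i$. The action of $\Gamma$ extends to a continuous trace preserving action $\beta$ of $G_i$ on $Q=Q_0''$, and this action preserves $Q_0$. The next lemma adapts an idea from \cite{CP13}; see also \cite{Pe14,BBHP}.

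\begin{lem}\label{lem:smooth}
The group $G_i^+$ acts trivially on $Q_0$.
\end{lem}

\begin{proof}
Let $\gamma$ be as in Lemma \ref{lem:hyperbolic}. Let $E_U$ and $E_Q$ be the trace preserving conditional expectations onto $\pi(\Gamma_U)'\cap\tM$ and onto $Q$. Put $a=E_Q(\pi(\gamma))$. It is the $\|\cdot\|_2$-limit of $E_U(\pi(\gamma))$ as $U$ decreases to $\{e\}$. Each $E_U(\pi(\gamma))$ lies in the $\|\cdot\|_2$-closed convex hull of the conjugates of $\pi(\gamma)$ under $\pi(\Gamma_U)$. So $a\in M$. Moreover $a\neq0$, since $\tau(a)=\varphi(\gamma)$.

The expectation $E_Q$ is $\Gamma$-equivariant, so $\beta_{\gamma_i}(a)=a$. We claim that $a$ is fixed by $G_i^+$. Let $a'$ be the component of $a$ in $L^2(Q)\ominus L^2(Q)^{G_i^+}$. It is also fixed by $\gamma_i$. Write $\gamma_i^n=h_nc_n$, with $h_n\in G_i^+$ and $c_n$ in a fixed compact set. Then $h_n\to\infty$, and we may assume that $c_n$ converges along a subsequence. Along that subsequence, the Howe--Moore property gives $\|a'\|_2^2=\langle\beta_{h_n}\beta_{c_n}a',a'\rangle\to0$. This proves the claim.

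For $z\in Q_0$, we apply $E_Q$ to $\pi(\gamma)z=\beta_{\gamma_i}(z)\pi(\gamma)$ and obtain
\[
az=\beta_{\gamma_i}(z)a.
\]
Let $h\in G_i^+$. We may apply $\beta_h$ to this identity, and we may also substitute $\beta_h(z)$ for $z$ in it. Comparing the results gives $\beta_{h\gamma_i}(z)a=\beta_{\gamma_ih}(z)a$. Thus the commutator $h\gamma_ih^{-1}\gamma_i^{-1}$ belongs to
\[
H=\{c\in G_i^+:\beta_c(w)a=wa\text{ for all }w\in Q_0\}.
\]
The set $H$ is a closed subgroup of $G_i^+$. It is normal in $G_i^+$, because $a$ is $G_i^+$-invariant.

Choosing $h$ that does not preserve the axis of $\gamma_i$, we see that $H$ acts nontrivially on $T_i$. A compact normal subgroup of $G_i^+$ fixes a vertex, hence all vertices of that type, hence all of $T_i$. So $H$ is not compact. The Howe--Moore property, applied to $L^2(G_i^+/H)$, now shows that $H=G_i^+$.

We have shown that $(\beta_c(w)-w)a=0$ for all $c\in G_i^+$ and $w\in Q_0$. Conjugate this identity by $\pi(\delta)$, for $\delta\in\Gamma$. Since $G_i^+$ is normal in $G_i$, we get $(\beta_c(w)-w)\pi(\delta)a=0$ for all $c$, $w$ and $\delta$. So $\beta_c(w)-w$ annihilates $MaM$. As $M$ is a factor and $a\neq0$, the span of $MaM$ is weakly dense in $M$. Hence $\beta_c(w)=w$.
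\end{proof}

We now induce the conjugation action to $G$. Let $N$ be the von Neumann algebra of essentially bounded measurable maps $F:G\to M$ such that $F(g\gamma)=\pi(\gamma)^*F(g)\pi(\gamma)$ for $\gamma\in\Gamma$. It carries the trace $\tau_N(F)=\int_{G/\Gamma}\tau(F(g))\dd m$, where $m$ is the invariant probability measure. It also carries the trace preserving action $(\sigma_hF)(g)=F(h^{-1}g)$ of $G$. Since $M=\pi(\Gamma)''$ is a factor, $L^2(N)^G=\C1$.

If $F$ is invariant under a compact open subgroup $U<G$, then it is locally constant, and
\[
\|F\|_2^2=\sum_{Ug\Gamma\in U\backslash G/\Gamma}m(Ug\Gamma/\Gamma)\,\|F(g)\|_2^2.
\]
The weights in this sum are positive and summable. So a bounded sequence in $N^U$ tends to $0$ in $L^2(N)$ if and only if it tends to $0$ in $L^2(M)$ at every point of $G$. The same is true for limits along an ultrafilter.

\begin{lem}\label{lem:transfer}
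Fix $i$ and a compact open subgroup $U=\prod_jU_j$ of $G$. Let $(z_n)$ be a bounded sequence in $N^U$. Suppose that $\|\sigma_hz_n-z_n\|_2\to0$ for all $h\in G_j$ and all $j\neq i$. Then $\|\sigma_hz_n-z_n\|_2\to0$ for all $h\in G_i^+$.
\end{lem}

\begin{proof}
Fix a nonprincipal ultrafilter $\omega$ and take for $\tM$ the tracial ultrapower $M^\omega$. Define $Z:G\to\tM$ by $Z(g)=(z_n(g))_n$. Then $Z(g\gamma)=\pi(\gamma)^*Z(g)\pi(\gamma)$ for $\gamma\in\Gamma$. By the remark above, $Z$ is left invariant under $U_i\times\prod_{j\neq i}G_j$. In particular $Z(\gamma)=Z(e)$ whenever $\gamma_i\in U_i$. So $Z(e)$ commutes with $\pi(\Gamma_{U_i})$, and it belongs to $Q_0$.

Given $g\in G$, choose $\gamma\in\Gamma$ with $\gamma_i\in U_ig_i$. Then
\[
Z(g)=Z(\gamma)=\beta_{\gamma_i}^{-1}(Z(e))=\beta_{g_i}^{-1}(Z(e)).
\]
By Lemma \ref{lem:smooth}, it follows that $Z(h^{-1}g)=Z(g)$ for all $h\in G_i^+$ and $g\in G$. Hence $\lim_\omega\|\sigma_hz_n-z_n\|_2=0$. Since $\omega$ is arbitrary, the lemma follows.
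\end{proof}

Next we introduce a Laplacian for each factor. Fix a vertex $o_i\in T_i$ with stabilizer $K_i<G_i$, and put $K=\prod_iK_i$. For each vertex $v$ at distance $2$ from $o_i$, choose an element of $G_i^+$ that exchanges $o_i$ and $v$. Let $\Sigma_i$ be the finite set of chosen elements. Then $s^2\in K_i$ for all $s\in\Sigma_i$. The set $K_i\cup\Sigma_i$ generates $G_i$, because any two vertices of the same type are joined by steps of length $2$.

For $\xi\in L^2(N)^{K_i}$, put
\[
\Delta_i\xi=\sum_{s\in\Sigma_i}(\xi-\sigma_s\xi).
\]
The vector $\sigma_s\xi$ depends only on the vertex $so_i$, and $K_i$ permutes these vertices. So $\Delta_i$ preserves $L^2(N)^{K_i}$. It commutes with $G_j$ for $j\neq i$. Using $s^2\in K_i$, we find
\begin{equation}\label{eq:dirichlet}
\langle\Delta_i\xi,\eta\rangle=\frac12\sum_{s\in\Sigma_i}\langle\xi-\sigma_s\xi,\eta-\sigma_s\eta\rangle\qquad(\xi,\eta\in L^2(N)^{K_i}).
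\end{equation}
Thus the $\Delta_i$ are commuting positive operators on $L^2(N)^K$. The kernel of their sum $\Delta=\sum_i\Delta_i$ is $L^2(N)^G=\C1$.

Finally, let $f(t)=\max(-1,\min(t,1))$. For self-adjoint $a,b\in N$ we have
\begin{equation}\label{eq:monotone}
\|f(a)-f(b)\|_2^2\leq\tau_N\big((a-b)(f(a)-f(b))\big).
\end{equation}
To see this, use Connes' joint distribution \cite{Co76}. It is a probability measure $\nu$ on $\R^2$ such that $\tau_N(f_1(a)f_2(b))=\int f_1(t)f_2(t')\dd\nu$ for continuous $f_1$ and $f_2$. The two sides of \eqref{eq:monotone} are the $\nu$-integrals of $(f(t)-f(t'))^2$ and of $(t-t')(f(t)-f(t'))$. The first integrand is at most the second, because $f$ is nondecreasing and $1$-Lipschitz.

\begin{proof}[Proof of Theorem \ref{thm:full}]
We may assume that $x_n=x_n^*$, $\tau(x_n)=0$ and $\|x_n\|\leq1$. We must show that $\|x_n\|_2\to0$.

Fix a Borel fundamental domain $\mathscr F\subset G$ for $\Gamma$. Define $y_n'\in N$ by $y_n'(g\gamma)=\pi(\gamma)^*x_n\pi(\gamma)$ for $g\in\mathscr F$ and $\gamma\in\Gamma$. By dominated convergence, $\|\sigma_hy_n'-y_n'\|_2\to0$ for every $h\in G$. Let $y_n\in N^K$ be the average of $y_n'$ over $K$. By dominated convergence again, $\|y_n-y_n'\|_2\to0$. So $y_n$ is self-adjoint, $\tau_N(y_n)=0$, $\|y_n\|\leq1$, and
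\[
\langle\Delta_iy_n,y_n\rangle\to0\qquad(1\leq i\leq r).
\]
Since $\|y_n'\|_2=\|x_n\|_2$, it suffices to show that $\|y_n\|_2\to0$.

As $y_n\perp\ker\Delta$, we can choose $\eps_n>0$ such that $\zeta_n=(\Delta+\eps_n)^{-1}y_n$ satisfies $\|\eps_n\zeta_n\|_2\leq1/n$. The operator $\Delta$ is a multiple of $1-P$, where $P$ is a $*$-preserving contraction of $N^K$. The Neumann series therefore shows that $\zeta_n$ is a self-adjoint element of $N^K$. We have
\begin{equation}\label{eq:divergence}
y_n=\eps_n\zeta_n+\sum_{i=1}^r\sum_{s\in\Sigma_i}\eta_{n,s},\qquad\text{where }\eta_{n,s}=\zeta_n-\sigma_s\zeta_n.
\end{equation}
We have no bound on the norms of the $\eta_{n,s}$, but we can control their truncations.

\smallskip
\noindent\textbf{Claim.} For every $i$ and every $s\in\Sigma_i$, we have $\|f(\eta_{n,s})\|_2\to0$.

\smallskip
Write $\eta_n=\eta_{n,s}$ and $z_n=f(\eta_n)$. These elements are invariant under $K_j$ for $j\neq i$, and under $K_i\cap sK_is^{-1}$. Fix $j\neq i$ and put $w_n=\Delta_j(\Delta+\eps_n)^{-1}y_n$. Then $\Delta_j\eta_n=w_n-\sigma_sw_n$. The operator $\Delta_j(\Delta+\eps_n)^{-1}$ is a contraction of $L^2(N)^K$ that commutes with $\Delta_i$. So by \eqref{eq:dirichlet},
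\[
\|\Delta_j\eta_n\|_2^2\leq2\langle\Delta_iw_n,w_n\rangle\leq2\langle\Delta_iy_n,y_n\rangle\to0.
\]
Now apply \eqref{eq:monotone} to $a=\eta_n$ and $b=\sigma_{s'}\eta_n$, and sum over $s'\in\Sigma_j$. Using \eqref{eq:dirichlet} and $\|z_n\|\leq1$, we obtain
\[
\frac12\sum_{s'\in\Sigma_j}\|z_n-\sigma_{s'}z_n\|_2^2\leq\langle\Delta_j\eta_n,z_n\rangle\leq\|\Delta_j\eta_n\|_2\to0.
\]
Since $K_j\cup\Sigma_j$ generates $G_j$, it follows that $\|\sigma_hz_n-z_n\|_2\to0$ for all $h\in G_j$. This holds for every $j\neq i$. So Lemma \ref{lem:transfer} gives $\|\sigma_sz_n-z_n\|_2\to0$.

On the other hand, $s^2\in K_i$ implies that $\sigma_s\eta_n=-\eta_n$. As $f$ is odd, $\sigma_sz_n=-z_n$. This proves the Claim.

\smallskip
Let $q_{n,s}$ be the spectral projection of $|\eta_{n,s}|$ associated with $(1,\infty)$. Then
\[
\tau_N(q_{n,s})\leq\|f(\eta_{n,s})\|_2^2,\qquad\eta_{n,s}(1-q_{n,s})=f(\eta_{n,s})(1-q_{n,s}).
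\]
Let $q_n$ be the supremum of the finitely many projections $q_{n,s}$. By the Claim, $\tau_N(q_n)\to0$, and $\|\eta_{n,s}(1-q_n)\|_2\to0$ for each $s$. So \eqref{eq:divergence} gives $\|y_n(1-q_n)\|_2\to0$. Finally $\|y_nq_n\|_2^2\leq\tau_N(q_n)\to0$, because $\|y_n\|\leq1$. Hence $\|y_n\|_2\to0$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:gap}}

We show that $\Gamma$ has property \Ttr{}. By Lemmas \ref{lem:reduction} and \ref{lem:Ttr}, we may assume that $\Gamma$ is a higher rank $S$-arithmetic subgroup of a simply connected, absolutely almost simple group $\bfG$ over a number field $K$. By Lemma \ref{lem:infiniteS}, we may assume that $S$ is finite. By Lemma \ref{lem:Ttr} again, we may assume that $\Gamma=\bfG(K)\cap U$ for a compact open subgroup $U<\bfG(\A^S)$.

Let $G_1,\dots,G_r$ be the noncompact groups among the $\bfG(K_v)$, $v\in S$. Then $\Gamma$ is a lattice in $G=\prod_iG_i$. If $r=1$, then $G$ has rank at least $2$, and $\Gamma$ has property (T).

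Suppose that $r\geq2$. Let $U'$ be the product of $U$ with the compact groups $\bfG(K_v)$, $v\in S$. Then $G/\Gamma$ is an open $G$-orbit in $U'\backslash\bfG(\A)/\bfG(K)$. So $L^2_0(G/\Gamma)$ embeds $G$-equivariantly in $L^2_0(\bfG(\A)/\bfG(K))$. By Theorem \ref{thm:clozel}, no $G_j$ has almost invariant vectors in it. Theorem \ref{thm:transfer} concludes the proof. \qed

\subsection{Proofs of Theorems \ref{thm:lattices} and \ref{thm:arithmetic}}

We start with the simply connected case.

\begin{prop}\label{prop:sc}
Let $\bfG$ be a simply connected, absolutely almost simple group over a global field $K$. Every higher rank $S$-arithmetic group $\Gamma\leq\bfG(K)$ is charfinite.
\end{prop}

\begin{proof}
By Theorem \ref{thm:known}, only (P5) remains to be proved. If $K$ is a number field, it follows from Theorem \ref{thm:gap} and \eqref{eq:P5}. So let $K$ have positive characteristic. By Theorem \ref{thm:known}(3), we may assume that $\rk_{K_v}(\bfG)\leq1$ for all $v\in S$. Let $\varphi$ be an extremal character that is not supported on the center of $\bfG$. By (P2), $M_\varphi$ is amenable.

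Suppose first that $S$ is finite. Let $G_1,\dots,G_r$ be the noncompact groups among the $\bfG(K_v)$, $v\in S$. They have rank one, so $r\geq2$, and their actions on their Bruhat--Tits trees satisfy $(*)$. The group $\Gamma$ is a lattice in $\prod_iG_i$, with dense image in each factor by Subsection \ref{ss:alg}. A noncentral element of $\Gamma$ acts nontrivially on each of the trees. Theorem \ref{thm:full} therefore shows that $\dim M_\varphi<\infty$.

Suppose now that $S$ is infinite, and let $\Gamma_0\leq\Gamma$ be given by Lemma \ref{lem:infiniteS}. It is charfinite by the previous case. The character $\varphi|_{\Gamma_0}$ generates a von Neumann subalgebra of $M_\varphi$, which is amenable. By Lemma \ref{lem:decomposition}, $\pi_\varphi|_{\Gamma_0}$ has a nonzero finite dimensional subrepresentation. So the tracial representation $\pi_\varphi\otimes\overline{\pi_\varphi}$ has a nonzero $\Gamma_0$-invariant vector. This vector is $\Gamma$-invariant by Lemma \ref{lem:infiniteS}. Hence $\dim M_\varphi<\infty$.
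\end{proof}

\begin{proof}[Proofs of Theorems \ref{thm:lattices} and \ref{thm:arithmetic}]
Let $\Gamma$ be a lattice as in Theorem \ref{thm:lattices}, or a higher rank $S$-arithmetic group with finite abelianization. By Lemma \ref{lem:reduction}, $\Gamma$ has a finite index subgroup $\Lambda/F$, where $F$ is finite and $\Lambda$ is as in Proposition \ref{prop:sc}. Finite index subgroups of $\Lambda$ are again of this form, so we may assume that $\Lambda/F$ is normal in $\Gamma$. Proposition \ref{prop:sc} and Lemma \ref{lem:overgroup} show that $\Gamma$ is charfinite.

Conversely, a charfinite group has finite abelianization, by (P4). The last assertion of Theorem \ref{thm:arithmetic} follows from Theorem \ref{thm:known}(2).
\end{proof}

\begin{rem}\label{rem:center}
Let $G$ be a connected semisimple Lie group of real rank at least $2$, without compact factors and with arbitrary center. Let $\Gamma<G$ be an irreducible lattice. Then every extremal character $\varphi$ of $\Gamma$ is finite dimensional or supported on $Z=\Gamma\cap\mathscr Z(G)$. The corresponding reduction for non-uniform lattices is in \cite{DGGHL}.

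Indeed, $\Gamma/Z$ is an irreducible lattice in the adjoint group. It has trivial amenable radical, and it is charfinite by Theorem \ref{thm:lattices}. Since $\pi_\varphi$ is scalar on $Z$, the function $|\varphi|^2$ is a character of $\Gamma/Z$. If $\dim M_\varphi=\infty$, then $\pi_\varphi$ is weakly mixing, and so is $\pi_\varphi\otimes\overline{\pi_\varphi}$. Lemma \ref{lem:decomposition} then gives $|\varphi|^2=1_Z$.
\end{rem}

\subsection{Proof of Theorem \ref{thm:trees}}

Conditions (P1)--(P4) are established in \cite{BBHP}; see Theorem D of that paper and the remark that follows it. It remains to prove (P5).

The projection $\Gamma\to G_i$ is injective for each $i$. Indeed, its kernel is a discrete subgroup of $\prod_{j\neq i}G_j$, and it is normal there because $\Gamma$ has dense image. So each element of the kernel has open centralizer in this product. By \cite[Proposition 3.1.2]{BM00a}, the identity is the only element of $G_j$ with open centralizer. Hence the kernel is trivial.

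Let $\varphi$ be an extremal character that is not supported on $\Rad(\Gamma)$. Then $M_\varphi$ is amenable by (P2), and $\varphi(\gamma)\neq0$ for some $\gamma\neq e$. This element acts nontrivially on every $T_i$. Theorem \ref{thm:full} shows that $\dim M_\varphi<\infty$. So $\Gamma$ is charfinite.

As observed in \cite{BBHP}, the simple groups of \cite{BM00b} satisfy the hypotheses of the theorem. They have trivial amenable radical. Being infinite, finitely generated and simple, they have no nontrivial finite dimensional representation, by Malcev's theorem. So $1$ and $\delta_e$ are their only extremal characters. \qed

\begin{thebibliography}{DGGHL25}

\bibitem[BBH23]{BBH} U. Bader, R. Boutonnet, C. Houdayer, \emph{Charmenability of higher rank arithmetic groups}. Ann. H. Lebesgue \textbf{6} (2023), 297--330.

\bibitem[BBHP22]{BBHP} U. Bader, R. Boutonnet, C. Houdayer, J. Peterson, \emph{Charmenability of arithmetic groups of product type}. Invent. Math. \textbf{229} (2022), 929--985.

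\bibitem[BGL24]{BGL24} U. Bader, T. Gelander, A. Levit, \emph{Spectral gap for products and a strong normal subgroup theorem}. Preprint, 2024.

\bibitem[Be90]{Be90} B. Bekka, \emph{Amenable unitary representations of locally compact groups}. Invent. Math. \textbf{100} (1990), 383--401.

\bibitem[Be07]{Be07} B. Bekka, \emph{Operator-algebraic superrigidity for $\SL_n(\Z)$, $n\geq3$}. Invent. Math. \textbf{169} (2007), 401--425.

\bibitem[BHV08]{BHV08} B. Bekka, P. de la Harpe, A. Valette, \emph{Kazhdan's property (T)}. Cambridge University Press, 2008.

\bibitem[BH21]{BH21} R. Boutonnet, C. Houdayer, \emph{Stationary characters on lattices of semisimple Lie groups}. Publ. Math. IH\'ES \textbf{133} (2021), 1--46.

\bibitem[BM00a]{BM00a} M. Burger, S. Mozes, \emph{Groups acting on trees: from local to global structure}. Publ. Math. IH\'ES \textbf{92} (2000), 113--150.

\bibitem[BM00b]{BM00b} M. Burger, S. Mozes, \emph{Lattices in product of trees}. Publ. Math. IH\'ES \textbf{92} (2000), 151--194.

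\bibitem[Cl03]{Cl03} L. Clozel, \emph{D\'emonstration de la conjecture $\tau$}. Invent. Math. \textbf{151} (2003), 297--328.

\bibitem[Co76]{Co76} A. Connes, \emph{Classification of injective factors}. Ann. of Math. \textbf{104} (1976), 73--115.

\bibitem[CP24]{CP13} D. Creutz, J. Peterson, \emph{Character rigidity for lattices and commensurators}. Amer. J. Math. \textbf{146} (2024), 687--711.

\bibitem[DGGHL25]{DGGHL} A. Dogon, M. Glasner, Y. Gorfine, L. Hanany, A. Levit, \emph{Non-uniform higher-rank lattices are character rigid}. arXiv:2507.21862.

\bibitem[DV25]{DV25} A. Dogon, I. Vigdorovich, \emph{Hyperlinearity, stability and asymptotic spectral gap of higher rank lattices}. arXiv:2506.20843.

\bibitem[Fo95]{Fo95} G. B. Folland, \emph{A course in abstract harmonic analysis}. CRC Press, 1995.

\bibitem[Ho22]{Ho21} C. Houdayer, \emph{Noncommutative ergodic theory of higher rank lattices}. Proceedings of the International Congress of Mathematicians, 2022.

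\bibitem[HM79]{HM79} R. Howe, C. C. Moore, \emph{Asymptotic properties of unitary representations}. J. Funct. Anal. \textbf{32} (1979), 72--96.

\bibitem[Jo00]{Jo00} V. F. R. Jones, \emph{Ten problems}. Mathematics: frontiers and perspectives, 79--91, Amer. Math. Soc., 2000.

\bibitem[KS09]{KS09} D. Kelmer, P. Sarnak, \emph{Strong spectral gaps for compact quotients of products of $\mathrm{PSL}(2,\R)$}. J. Eur. Math. Soc. \textbf{11} (2009), 283--313.

\bibitem[LZ89]{LZ89} A. Lubotzky, R. J. Zimmer, \emph{Variants of Kazhdan's property for subgroups of semisimple groups}. Israel J. Math. \textbf{66} (1989), 289--299.

\bibitem[MY26]{MY26} S. Machado, Y. Yifrach, \emph{Local spectral gap and the Stuck--Zimmer conjecture}. arXiv:2609.39424.

\bibitem[Ma91]{Ma91} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}. Springer, 1991.

\bibitem[Pe14]{Pe14} J. Peterson, \emph{Character rigidity for lattices in higher-rank groups}. Preprint, 2014.

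\bibitem[PT16]{PT16} J. Peterson, A. Thom, \emph{Character rigidity for special linear groups}. J. Reine Angew. Math. \textbf{716} (2016), 207--228.

\bibitem[Ra89]{Ra89} M. S. Raghunathan, \emph{Discrete subgroups of algebraic groups over local fields of positive characteristics}. Proc. Indian Acad. Sci. Math. Sci. \textbf{99} (1989), 127--146.

\bibitem[SX91]{SX91} P. Sarnak, X. Xue, \emph{Bounds for multiplicities of automorphic representations}. Duke Math. J. \textbf{64} (1991), 207--227.

\bibitem[Se80]{Se80} J.-P. Serre, \emph{Trees}. Springer, 1980.

\bibitem[Sh00]{Sh00} Y. Shalom, \emph{Rigidity of commensurators and irreducible lattices}. Invent. Math. \textbf{141} (2000), 1--54.

\bibitem[Ti79]{Ti79} J. Tits, \emph{Reductive groups over local fields}. Proc. Sympos. Pure Math. \textbf{33}, Part 1, 29--69, Amer. Math. Soc., 1979.

\bibitem[Ve88]{Ve88} T. N. Venkataramana, \emph{On superrigidity and arithmeticity of lattices in semisimple groups over local fields of arbitrary characteristic}. Invent. Math. \textbf{92} (1988), 255--306.

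\end{thebibliography}

\end{document}
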